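\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.95in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Det}{\operatorname{Det}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Greg}{G^{\rm reg}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}

\title[Soliton resolution and phase winding in the BO equation]{Soliton resolution and phase winding \\ for periodic waves in the Benjamin--Ono equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the long-time behavior of a periodic wave of the Benjamin--Ono equation under an arbitrary Schwartz perturbation. Up to an error that tends to zero in $L^2(\R)$, the solution splits into a periodic wave with an explicit phase modulation, finitely many breathers, and radiation. No smallness or spectral assumption is made. The modulation is bounded in space and time, which answers a question of Chen, Grant, and Pelinovsky. Generically it is not small: its limit is a monotone function of $x/t$ whose total increment is a nonzero multiple of $2\pi$. A generic perturbation of size $\delta$ remains of this size in the uniform norm for a time exponentially long in $1/\delta$, and later becomes of order one. The proofs rest on a Fredholm determinant formula for solutions on the periodic background.
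\end{abstract}

\maketitle

\section{Introduction}

Long internal waves in a deep stratified fluid are governed by the Benjamin--Ono (BO) equation \cite{Ben,Ono},
\begin{equation}\label{BO}
u_t+2uu_x-|\partial_x|u_x=0 .
\end{equation}
Up to the symmetries of \eqref{BO}, its periodic waves are $U(x-ct)$, where
\begin{equation}\label{wave}
U(x)=\frac{1-r^2}{|1-re^{ix}|^2},\qquad c=\frac{1+r^2}{1-r^2},\qquad 0<r<1 .
\end{equation}
We study the solution $u$ with initial data $u_0=U+v_0$, where $v_0$ is a real Schwartz function, and we write $v=u-U(x-ct)$. The solution is global and smooth (Appendix \ref{app}). Since $u(-x,-t)$ is also a solution, we consider only $t\ge0$.

\subsection{Motivations and background references}

Linear stability of \eqref{wave} goes back to \cite{SM}. Orbital stability under periodic perturbations was obtained from Birkhoff coordinates in \cite{GK,GKT}, and from a Lyapunov functional by Chen, Grant, and Pelinovsky \cite{CGP}. The coercivity constant in \cite{CGP} tends to zero as the period of the perturbation grows, so that argument does not reach localized perturbations.

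For the Korteweg--de Vries (KdV) equation, Bukieda and de Rijk \cite{BdR} proved stability under small localized perturbations up to a phase that depends on $x$ and $t$. They bound the $L^2$ norm of this phase by a multiple of $1+t$, and they conjecture that growth like $t^{1/2}$ is generic in Hamiltonian systems with symmetry. The breathers of the BO equation leave no phase shift behind them \cite{CP}. For this reason it is asked in \cite{CGP} how BO waves respond to localized perturbations, and whether the modulation stays bounded in space and time.

On the zero background, soliton resolution for \eqref{BO} was proved by Gassot, G\'erard, and Miller \cite{GGM1}; see also \cite{BKV} for data near multi-solitons and \cite{GGM2} for the region $|x|\lesssim t^{1/2}$. On periodic backgrounds, modulated asymptotics were found for the Toda lattice by Kamvissis and Teschl \cite{KT} and for KdV by Mikikits-Leitner and Teschl \cite{MT}. Those works use steepest descent for local Riemann--Hilbert problems, whereas the scattering problem for \eqref{BO} is nonlocal. We know of no published long-time asymptotics for general localized perturbations of \eqref{wave}.

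{\em Our aim is to describe $u$ on the whole line as $t\to\infty$, for every Schwartz perturbation, and to decide from this description how large the modulation is.}

\subsection{Main results and applications}

Let $\langle f,g\rangle=\int f\bar g\,dy$, and let $\Pi$ be the projector onto the Hardy space $L^2_+$ of functions with Fourier support in $[0,\infty)$. The Lax operator is $L_wf=-if_y-\Pi(wf)$ on $L^2_+$. Put
\[
s=\sqrt{1-r^2},\quad a=-\frac1{s^2},\quad b=a+1=-\frac{r^2}{s^2},\quad P(\lambda)=-\lambda(a-\lambda)(b-\lambda).
\]
The spectrum of $L_U$ is $\Sigma=[a,b]\cup[0,\infty)$. We call $a,b,0$ the edges and $(-\infty,a)$, $(b,0)$ the gaps. The polynomial $P$ is positive exactly in the gaps. Define
\begin{gather*}
\rho(y)=\frac{s}{1-re^{iy}},\qquad \Theta(y)=\frac{e^{iy}-r}{1-re^{iy}},\qquad \chi_\lambda=\frac r{s^2}\Theta-\lambda,\\
\phi^-_\lambda=e^{i(\lambda-a)y}\rho,\qquad \phi^+_\lambda=e^{i\lambda y}\Theta .
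\end{gather*}
We write $\phi_\lambda$ for $\phi^-_\lambda$ if $\lambda<0$ and for $\phi_\lambda^+$ if $\lambda\geq0$. The Green function and the reflection coefficient are
\begin{equation}\label{beta}
G_\lambda(y,y')=\frac1{2\pi}\int_\Sigma\frac{\phi_\mu(y)\overline{\phi_\mu(y')}}{\mu-\lambda+i0}\,d\mu,\qquad
\beta(\lambda)=\big\langle(1-v_0G_\lambda)^{-1}v_0\chi_\lambda,\phi_\lambda\big\rangle .
\end{equation}
We show in Proposition \ref{p-spec} that $L_{u_0}$ has finitely many eigenvalues $\lambda_j$, all simple and in the gaps, and that $\beta$ is defined at every real point other than the edges and the eigenvalues. Throughout,
\[
\zeta=-\frac{x}{2t},\qquad E=re^{i(x-ct)} .
\]
The region $a<\zeta<b$ is the cone $|x-ct|<t$. The asymptotic state has three parts.

\smallskip
\underline{The modulation.} The limiting phase is the nondecreasing function
\begin{equation}\label{thinf}
\theta_\infty(\lambda)=\frac1{2\pi}\int_{[a,b]\cap(-\infty,\lambda)}\frac{|\beta(\mu)|^2}{|P(\mu)|}\,d\mu .
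\end{equation}
The fronts of the cone are described by
\[
\cE(\omega)=\int_0^\infty e^{-2i\omega\sigma}\,\frac{e^{i\sigma^2}-1}{\sigma}\,d\sigma,\qquad \cE_a=\cE\big(\sqrt t(\zeta-a)\big),\qquad \cE_b=\cE\big(\sqrt t(b-\zeta)\big).
\]
Fix a compact interval $I\subset(-\infty,0)$ that contains $[a,b]$ in its interior and contains no eigenvalue. Set $\theta=\theta_\infty(\zeta)$ for $\zeta\notin I$. For $\zeta\in I$ set
\begin{equation}\label{theta}
\theta(x,t)=\theta_\infty-2\operatorname{Arg}\Big(1+\frac{1_{\zeta<b}\,\beta\,\cE_a-1_{\zeta>a}\,re^{i\theta_\infty}\overline{\beta\,\cE_b}}{2\pi s\zeta}\Big),
\end{equation}
where $\beta$ and $\theta_\infty$ are evaluated at $\zeta$.

\smallskip
\underline{The breathers.} With the real constants $x_j$ of \eqref{xj}, let $B_j=-2\partial_x\arg\tau_j$, where
\begin{equation}\label{breather}
\tau_j=x+2\lambda_jt-x_j+\frac i2\Big(\frac1{|\lambda_j|}+\frac{1}{(a-\lambda_j)(b-\lambda_j)}\,\frac{1+E}{1-E}\Big).
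\end{equation}
Note that $\Im\tau_j$ is bounded below by a positive constant. The functions $U(x-ct)+B_j$ are the bright ($\lambda_j<a$) and dark ($b<\lambda_j<0$) breathers of \cite{CP}.

\smallskip
\underline{The radiation.} Let $u_{\rm rad}=-(\pi t)^{-1/2}\Re\big(e^{i\pi/4}\beta(\zeta)\,\Xi\big)$, where $\Xi=0$ in the gaps and
\[
\Xi=\begin{cases}\dfrac{e^{-it(\zeta-a)^2}}{\zeta}\,\rho\big(x-ct+\theta_\infty(\zeta)\big),& a<\zeta<b,\\[2mm]
\dfrac{e^{-it\zeta^2}}{\zeta-a}\,\Theta(x-ct)\Big(1+\dfrac1{(\zeta-b)(1-E)}\Big),&\zeta>0.\end{cases}
\]

Our main result is the soliton resolution on the periodic background.

\begin{theorem}\label{th1}
For every real Schwartz function $v_0$,
\begin{equation}\label{L2}
\lim_{t\to\infty}\Big\|u-U(x-ct+\theta)-\sum_jB_j-u_{\rm rad}\Big\|_{L^2(\R)}=0 .
\end{equation}
Moreover, there is $C>0$ such that for all large $t$,
\begin{equation}\label{Linf}
\Big\|u-U(x-ct+\theta)-\sum_jB_j\Big\|_{L^\infty(\R)}\le \frac{C\log t}{\sqrt t},\qquad \|\theta-\theta_\infty(\zeta)\|_{L^\infty(\R)}\le\frac C{\log t}.
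\end{equation}
The factor $\log t$ in the first bound can be dropped for an open dense set of $v_0$.
\end{theorem}

The next theorem answers the question of \cite{CGP}. A phase is determined only modulo $2\pi$, so we also state its boundedness intrinsically. Every period of $U$ carries the mass $2\pi$, and the mass of $v$ on an interval measures the number of crests gained or lost there.

\begin{theorem}\label{th2}
{\rm(i)} The function $\theta_\infty$ is bounded and continuous, and
\[
\sup_{t\ge0}\ \sup_{x_1<x_2}\Big|\int_{x_1}^{x_2}v(x,t)\,dx\Big|<\infty .
\]
{\rm(ii)} There is an integer $m\ge0$ such that $\theta_\infty(b)=2\pi m$. We have $m\ge1$ for an open dense set of $v_0$. If $m\geq1$, then
\begin{gather}
\liminf_{t\to\infty}\ \inf_{x_0\in\R}\|u(\cdot,t)-U(\cdot-x_0)\|_{L^\infty}\ge\max U-\min U,\label{inst}\\
\lim_{t\to\infty}\frac{\|v(\cdot,t)\|^2_{L^2}}t=8\sum_{k\ge1}r^{2k}\int_a^b\big(1-\cos k\theta_\infty(\lambda)\big)\,d\lambda>0 .\label{growth}
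\end{gather}
\end{theorem}

Thus the solution generically passes through every translate of $U$ inside the cone, however small $v_0$ is. Formula \eqref{growth} gives, for the BO equation, the rate $t^{1/2}$ predicted in \cite{BdR}. The loss of uniform smallness is extremely slow.

\begin{theorem}\label{th3}
Let $v_0=\delta g$ with a fixed real Schwartz function $g$. There are $c_0,C>0$ such that for small $\delta>0$,
\[
\|v(\cdot,t)\|_{L^\infty}\le C\delta,\qquad 0\le t\le e^{c_0/\delta}.
\]
If $\int Ug\,dx\neq0$, then $\|v(\cdot,t)\|_{L^\infty}\ge\max U-\min U-\delta$ for all $t\ge e^{C/\delta}$.
\end{theorem}

The constants in Theorems \ref{th1} and \ref{th2} depend on $v_0$. We do not treat perturbations without spatial decay or multi-phase backgrounds.

\subsection{Methods and organization of the paper}

Section \ref{s2} develops the scattering theory of $L_{u_0}$ relative to $L_U$. Its key step extends an identity of Wu \cite{Wu} to the periodic background. The logarithmic behavior at the edges and the differential equation for the determinant have known counterparts on the zero background \cite{KM,PS,Wu2}. The Bloch functions are those of \cite{DK,GK,CP}.

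In Section \ref{s3} we show that $v=-2\partial_x\arg\tau$ for a Fredholm determinant $\tau$. The starting point is G\'erard's explicit formula for decaying data \cite{G}. Finite determinants for rational data were derived from that formula in \cite{BGGM}, and a static perturbation determinant was used in \cite{Tal}. The kernel that defines $\tau$ is an explicit oscillatory integral, which we expand in Section \ref{s4}. At the edges its large part has rank one, and a determinant is affine along rank-one directions. This makes the estimates uniform in $x$. Theorem \ref{th1} is proved in Section \ref{s5}, and Theorems \ref{th2} and \ref{th3} in Section \ref{s6}.

\section{Eigenfunctions of the Lax operator and scattering data}\label{s2}

We write $f\equiv g$ if $f-g$ has Fourier support in $(-\infty,0]$. The kernel $f(y)\overline{g(y')}$ is denoted by $f\otimes g$, the adjoint of a kernel $K$ by $K^*$, and $d=y-y'$. A function of $y$ or of $(y,y')$ is called $O(\delta)$ if it is continuous and bounded by $C\delta(1+|y|+|y'|)^C$.

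\subsection{Bloch functions}

\begin{proposition}\label{p-bloch}
The map $f\mapsto\tilde f(\lambda)=(2\pi)^{-1/2}\langle f,\phi_\lambda\rangle$ is unitary from $L^2_+$ onto $L^2(\Sigma)$, and $(-i\partial_y-U)\phi_\lambda\equiv\lambda\phi_\lambda$ for $\lambda\in\Sigma$.
\end{proposition}

\begin{proof}
The functions $\rho,\Theta,e^{iy}\Theta,e^{2iy}\Theta,\dots$ form an orthonormal basis of the Hardy space of the circle, since $\Theta$ is a Blaschke factor and $\rho$ is the normalized reproducing kernel at its zero. The Floquet decomposition of $L^2_+$ then gives unitarity. For $\lambda\geq0$ we use $\Theta'=iU\Theta$. For $\lambda\in[a,b]$ we compute
\[
(-i\partial_y-U-\lambda)\phi_\lambda=-\frac{re^{i(\lambda-b)y}}{s(1-re^{-iy})}\equiv0 .\qedhere
\]
\end{proof}

At the edges we have
\begin{equation}\label{edges}
\chi_a=\frac{\phi_a}s,\quad \chi_b=\frac{r\phi_b}s,\quad\chi_0=\frac{r\phi_0}{s^2},\qquad \phi_b=r\phi_a+s\phi_0,\quad 1=s\phi_a-r\phi_0 .
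\end{equation}
Let $\sigma_a=\sigma_0=1$, $\sigma_b=-1$, and $k_e=\phi_e/(e-\lambda)$ for each edge $e$. Since $\chi_\lambda=\chi_e+e-\lambda$, partial fractions give
\begin{gather}
\sum_e\sigma_e\frac{\phi_e\otimes\phi_e}{e-\lambda}=\frac{\chi_\lambda\otimes\chi_\lambda}{P(\lambda)},\label{rank1}\\
\big(rk_a+sk_0-k_b,\ \ rk_b-k_a,\ \ sk_a-rk_0\big)=\Big(\frac rs,\ s\lambda,\ b-\lambda\Big)\frac{\chi_\lambda}{P(\lambda)} .\label{three}
\end{gather}

\subsection{A renormalized determinant}

Let $\mathcal K$ be the affine space of kernels $K$ for which $K^c=K+\frac1{2\pi}\log(-id)$ is continuous with polynomial growth. For $K\in\mathcal K$, the operator $v_0K$ is Hilbert--Schmidt on $L^2((1+y^2)^Mdy)$ for all large $M$. We define
\[
\Det K=\det{}_2(1-v_0K)\exp\Big(-\int v_0(y)K^c(y,y)\,dy\Big),\qquad \cA(K)=(\Det K)(1-v_0K)^{-1}v_0 .
\]
The following facts are consequences of the standard theory of $\det_2$ \cite[Ch.~9]{Si}. The maps $\Det$ and $\cA$ are entire in $K^c$ and in $v_0$. They are bounded, together with their derivatives, when $K^c=O(1)$. We have $\Det K^*=\overline{\Det K}$ and $\cA(K^*)=\cA(K)^*$. For rank-one perturbations,
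\begin{equation}\label{affine}
\Det(K+f\otimes g)=\Det K-\langle\cA(K)f,g\rangle,
\end{equation}
and neither $\cA(K)f$ nor $\cA(K)^*g$ changes when a multiple of $f\otimes g$ is added to $K$. Finally, $\Det$ is invariant under conjugation by $e^{i\eta y}$, $\eta\in\R$. Hence its derivative at $K$ in the direction $(y-y')K$ is zero.

Split $G_\lambda=G^-_\lambda+G_\lambda^+$ into the integrals over $[a,b]$ and $[0,\infty)$. With Euler's constant $\gamma_E$,
\begin{equation}\label{Gplus}
\begin{split}
G^+_\lambda&=\frac{\phi^+_\lambda\otimes\phi^+_\lambda}{2\pi}\int_d^\infty\frac{e^{-i\lambda\sigma}}{\sigma+i0}\,d\sigma\\
&=-\frac{\phi^+_\lambda\otimes\phi^+_\lambda}{2\pi}\Big(\log(-id)+\log(-\lambda+i0)+\gamma_E+\int_0^d\frac{e^{-i\lambda\sigma}-1}\sigma\,d\sigma\Big).
\end{split}
\end{equation}
Thus $G_\lambda\in\mathcal K$, and we put $D(\lambda)=\Det G_\lambda$. Near $\Sigma$ we can write
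\begin{equation}\label{reg}
G_\lambda=\Greg_\lambda+\ell_0(\lambda)\,\phi\otimes\phi,
\end{equation}
where $\Greg_\lambda$ is Hermitian and smooth in $\lambda$, also across the edges. Near $[a,b]$ we take $\phi=\phi^-_\lambda$ and $\ell_0=\frac1{2\pi}\int_a^b(\mu-\lambda+i0)^{-1}d\mu$. Near $[0,\infty)$ we take $\phi=\phi^+_\lambda$ and $\ell_0=-\frac1{2\pi}\log(-\lambda+i0)$. By \eqref{affine},
\begin{equation}\label{D0n}
D=D_0-n\ell_0,\qquad D_0=\Det\Greg_\lambda,\qquad n=\langle\cA(\Greg_\lambda)\phi,\phi\rangle,
\end{equation}
where $D_0$ and $n$ are real and smooth. The function $N=\langle\cA(\Greg_\lambda)\chi_\lambda,\phi\rangle$ is smooth as well, and $N=\beta D$ on $\Sigma$ and near $[a,b]$. By \eqref{edges},
\begin{equation}\label{Nn}
N(a)=n(a)/s,\qquad N(b)=rn(b)/s .
\end{equation}

\subsection{The spectrum of $L_{u_0}$}

\begin{proposition}\label{p-spec}
{\rm(i)} The functions $D_0$ and $n$ have no common zero in $\Sigma$. Hence $D\ne0$ in the interior of $\Sigma$, and $|D|$ is bounded below near the edges.

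{\rm(ii)} The eigenvalues $\lambda_j$ of $L_{u_0}$ are the zeros of $D$ in the gaps. They are finite in number and simple, and $D'(\lambda_j)\neq0$. If $\psi_j$ is a normalized eigenfunction, then
\begin{equation}\label{wu}
|\langle v_0\psi_j,\chi_{\lambda_j}\rangle|^2=2\pi P(\lambda_j).
\end{equation}
The differential of $\Det$ at $G_{\lambda_j}$ is $K\mapsto D'(\lambda_j)\langle Kv_0\psi_j,v_0\psi_j\rangle$.

{\rm(iii)} We have $\bar D/D=e^{i\theta_\infty}$ on $I$, and $\theta_\infty(b)\in2\pi\mathbb Z$.
\end{proposition}

\begin{proof}
Let $\lambda\in\R$ and $\psi\in L^2_+$. Suppose that $g=v_0\psi$ satisfies $\tilde g(\mu)=(\mu-\lambda)\tilde\psi(\mu)$ on $\Sigma$. Since $g$ decays rapidly, $\tilde g$ is smooth, and all its derivatives are in $L^2(\Sigma)$. If $\lambda\in\Sigma$, then $\tilde g(\lambda)=0$. In all cases $\tilde\psi\in H^1(\Sigma)$. The number $\int yv_0|\psi|^2dy=i\int_\Sigma\tilde g'\,\overline{\tilde\psi}\,d\mu$ is real. Taking the imaginary part and integrating by parts, we obtain
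\[
\|\psi\|^2=\sum_e\sigma_e(e-\lambda)|\tilde\psi(e)|^2=\frac{|\langle g,\chi_\lambda\rangle|^2}{2\pi P(\lambda)},
\]
where the last step is \eqref{rank1}. If $\lambda$ is an edge, the last expression is understood as a limit in $\lambda$ with $g$ fixed. This limit is zero, because $\langle g,\chi_\lambda\rangle$ vanishes at that edge by \eqref{edges}. In the interior of $\Sigma$ we have $P<0$. Hence $\psi=0$ whenever $\lambda\in\Sigma$. In the gaps we obtain \eqref{wu}, which also shows that eigenvalues are simple.

Suppose that $D_0(\lambda)=n(\lambda)=0$ with $\lambda\in\Sigma$. Then $\Det(\Greg_\lambda+i\phi\otimes\phi)=0$. So there is a rapidly decaying $g\ne0$ with $g=v_0\psi$ and $\psi=\Greg_\lambda g+i\langle g,\phi\rangle\phi$. Since $\langle\psi,g\rangle$ is real, $\langle g,\phi\rangle=0$. By \eqref{reg}, $\psi$ is then the element of $L^2_+$ with $\tilde\psi=\tilde g/(\mu-\lambda)$; at an edge this follows by passing to the limit. Thus $\psi=0$, a contradiction. The rest of (i) follows from \eqref{D0n}, since $\Im\ell_0=-\frac12$ inside $\Sigma$ and $\ell_0$ diverges logarithmically at the edges.

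In the gaps, $D$ is real analytic and vanishes exactly at the eigenvalues. There are finitely many of them by (i) and the bound $L_{u_0}\geq-\|u_0\|_{L^\infty}$. Integration by parts in \eqref{beta} and \eqref{rank1} give $\partial_\lambda G_\lambda=i(y-y')G_\lambda+\chi_\lambda\otimes\chi_\lambda/(2\pi P)$. Hence
\begin{equation}\label{ode}
\frac{D'}{D}=-\frac{\langle T\chi_\lambda,\chi_\lambda\rangle}{2\pi P},\qquad T=(1-v_0G_\lambda)^{-1}v_0 .
\end{equation}
In the gaps, $T=v_0+v_0(L_{u_0}-\lambda)^{-1}\Pi v_0$. By \eqref{wu}, the residue of $D'/D$ at $\lambda_j$ is $1$. The differential of $\Det$ at $G_\lambda$ is
\[
K\mapsto-D(\lambda)\Big(\int v_0K(y,y)\,dy+\operatorname{tr}\big(v_0(L_{u_0}-\lambda)^{-1}\Pi v_0K\big)\Big).
\]
Letting $\lambda\to\lambda_j$ completes (ii).

On $(a,b)$ we have $T-T^*=T^*(G_\lambda-G_\lambda^*)T=-iT^*(\phi_\lambda\otimes\phi_\lambda)T$. So \eqref{ode} gives $(-2\arg D)'=|\beta|^2/(2\pi|P|)$. By (i) and \eqref{D0n}, $\arg D$ tends to a multiple of $\pi$ at $a$ and at $b$. Since $D$ is real in the gaps, (iii) follows.
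\end{proof}

\section{A determinant formula for the solution}\label{s3}

Let $t>0$ and $\Im z>0$. In this section $z$ replaces $x$ in the definitions of $\zeta$ and $E$. Put
\[
\eps=\frac1{2t},\qquad \varphi(\lambda)=t(\lambda-\zeta)^2,\qquad \omega_e=e^{i\varphi(e)},\qquad\text{so that}\quad E=r\omega_b/\omega_a .
\]
Let $\hat f(\xi)=\int e^{-i\xi y}f\,dy$ and $I_+f=\hat f(0^+)$. Let $X^*$ act on $L^2_+$ as $i\partial_\xi$ on $\hat f|_{(0,\infty)}$. For bounded real $w$, the operator $X^*-2tL_w$ on its maximal domain is maximal dissipative. We write $S_w=(X^*-2tL_w-z)^{-1}$, so that $\|S_w\|\le1/\Im z$. G\'erard's theorem \cite{G} states that the solution $\Phi_tw$ of \eqref{BO} with real data $w\in H^2(\R)$ satisfies
\begin{equation}\label{gerard}
(\Pi\Phi_tw)(z)=\Gamma(t,w):=\frac1{2\pi i}I_+S_w\Pi w .
\end{equation}

Let $R=-2tS_U$. Then $g=R\Pi f$ is the unique element of $L^2_+$ such that
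\begin{equation}\label{Req}
(-i\partial_y-U-\eps y-\zeta)g\equiv f .
\end{equation}
To compute $R$, we introduce
\begin{gather*}
V=-\frac{it}{\pi}\iint_{a<\lambda<\mu<b}e^{i\varphi(\mu)-i\varphi(\lambda)}\phi_\lambda\otimes\phi_\mu\,d\lambda\,d\mu,\qquad
H=-\frac{it}{\pi}\iint_{0<\lambda<\mu}e^{i\varphi(\mu)-i\varphi(\lambda)}\phi_\lambda\otimes\phi_\mu\,d\lambda\,d\mu,\\
F(y)=\int_a^be^{-i\varphi}\phi_\lambda\,d\lambda,\qquad F_-(y')=\int_a^be^{i\varphi}\bar\phi_\mu\,d\mu,\qquad F_+(y')=\int_0^\infty e^{i\varphi}\bar\phi_\mu\,d\mu,\\
p(y)=1-\frac{2itr\omega_b}{s(1-E)}F(y),\qquad Q(y')=\frac{\rho(z-ct)}{\omega_a}F_-(y')+\frac{\Theta(z-ct)}{\omega_0}F_+(y').
\end{gather*}

\begin{proposition}\label{p-kernel}
The kernel of $R$ is
\begin{equation}\label{R}
R=V+H-\frac{it}{\pi(1-E)}F(y)\Big(EF_-(y')+\frac{s\omega_b}{\omega_0}F_+(y')\Big).
\end{equation}
It belongs to $\mathcal K$ and is continuous in $z$ up to the real axis. We have $I_+R\Pi f=-2it\int Qf\,dy$. The function $p-1$ is the $L^2_+$ solution of \eqref{Req} with right-hand side $U$. Finally,
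\begin{equation}\label{comm}
\partial_zR=-i\eps(y-y')R+\frac i{2\pi}\,p(y)Q(y').
\end{equation}
\end{proposition}

\begin{proof}
Let $\tilde g$ be smooth on $\Sigma$ with bounded support. Use $y\phi_\lambda=-i\partial_\lambda\phi_\lambda$ and \eqref{edges} to get
\[
\sqrt{2\pi}\,yg=\int_\Sigma i\tilde g'\phi_\lambda\,d\lambda+i\big(r\tilde g(a)+s\tilde g(0)-\tilde g(b)\big)\phi_b+i\big(s\tilde g(a)-r\tilde g(0)\big).
\]
The constant term shows that $I_+g=\sqrt{2\pi}(s\tilde g(a)-r\tilde g(0))$. By Proposition \ref{p-bloch}, \eqref{Req} holds if
\begin{equation}\label{bvp}
(\lambda-\zeta)\tilde g-i\eps\tilde g'=\tilde f\ \text{ on }\Sigma,\qquad \tilde g(b)=r\tilde g(a)+s\tilde g(0).
\end{equation}
We solve \eqref{bvp} for smooth $\tilde f$ of bounded support with the integrating factor $e^{i\varphi}$. This gives \eqref{R} and the formula for $I_+R$, and both extend by density.

Next, $U\equiv r\phi_b/s$. To solve \eqref{Req} with right-hand side $\phi_b$, take $\tilde g=Ce^{-i\varphi}1_{[a,b]}$ with $r\tilde g(a)-\tilde g(b)=2it\sqrt{2\pi}$. This gives the formula for $p$.

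In $H$, put $\mu=\lambda+\eps(\sigma-d)$ and integrate in $\lambda$. We obtain
\begin{equation}\label{H}
H=\frac{\Theta\otimes\Theta}{2\pi}J,\qquad J=e^{i\zeta d+i\eps(y^2-y'^2)/2}\int_d^\infty e^{-i(\zeta+\eps y)\sigma+i\eps\sigma^2/2}\frac{d\sigma}{\sigma+i0}.
\end{equation}
For $\Im z\ge0$ and $\sigma\geq d$ we have $|e^{-i\zeta(\sigma-d)}|\le1$. Van der Corput's lemma on $\sigma\ge1$ then shows that $H\in\mathcal K$, continuously for $\Im z\ge0$. The same lemma bounds $F_+$, and the other terms in \eqref{R} are smooth.

It remains to prove \eqref{comm}. On the integrands of $V$ and $H$, the operator $\mathcal D=\partial_\zeta-i(y-y')$ acts as $-\partial_\lambda-\partial_\mu$. Therefore
\begin{equation}\label{DV}
\mathcal DV=-\frac{it}\pi\Big(\frac{\phi_a(y)}{\omega_a}F_--\omega_bF\bar\phi_b(y')\Big),\qquad\mathcal DH=-\frac{it}{\pi\omega_0}\phi_0(y)F_+ .
\end{equation}
In the same way,
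\begin{equation}\label{DF}
(\partial_\zeta-iy)F=\frac{\phi_a}{\omega_a}-\frac{\phi_b}{\omega_b},\quad(\partial_\zeta+iy')F_-=\omega_a\bar\phi_a-\omega_b\bar\phi_b,\quad(\partial_\zeta+iy')F_+=\omega_0\bar\phi_0 .
\end{equation}
Also $\partial_\zeta E=-2itE$ and $\partial_\zeta(\omega_b/\omega_0)=-2itb\,\omega_b/\omega_0$. We now collect the terms of $\mathcal DR$, omitting the factor $-it/\pi$. Those without $F_\pm$ sum to $\frac{\omega_bF}{1-E}(r\bar\phi_a+s\bar\phi_0-\bar\phi_b)=0$. By \eqref{edges}, the coefficients of $F_-$ and $F_+$ are
\begin{align*}
\frac{\phi_a-r\phi_b}{\omega_a(1-E)}-\frac{2itE F}{(1-E)^2}&=\frac{\rho(z-ct)}{\omega_a}\,p,\\
\frac1{\omega_0}\Big(\phi_0+\frac{s(E\phi_a-r\phi_b)}{r(1-E)}-\frac{2its\omega_bF}{1-E}\Big(b+\frac E{1-E}\Big)\Big)&=\frac{\Theta(z-ct)}{\omega_0}\,p .
\end{align*}
Here we used $\Theta(z-ct)=-r+s^2E/(r(1-E))$. Since $\partial_z=-\eps\partial_\zeta$, we obtain \eqref{comm}.
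\end{proof}

The next proposition represents the solution by the determinant $\tau(z,t)=\Det R$.

\begin{proposition}\label{p-tau}
For $t>0$ and $\Im z\ge0$, we have $\tau\ne0$ and
\begin{equation}\label{tau}
\Pi v(z,t)=\frac1{2\pi}\int Q\,(1-v_0R)^{-1}(v_0p)\,dy=i\partial_z\log\tau .
\end{equation}
In particular, $v=-2\partial_x\arg\tau$ and $u=1-2\partial_x\arg\big((1-E)\tau\big)$ on the real line.
\end{proposition}

\begin{proof}
Fix $\Im z>0$. We apply \eqref{gerard} to truncations of $u$. For $w=0$,
\[
\widehat{S_0\Pi f}(\xi)=i\int_\xi^\infty e^{it(\eta^2-\xi^2)+iz(\eta-\xi)}\hat f(\eta)\,d\eta,\qquad \xi>0,
\]
so $I_+S_0$ is a bounded functional on $L^2_+$. The resolvent identities give
\begin{equation}\label{resid}
S_w=(1-2tS_w\Pi w)S_0,\qquad I_+S_w=I_+S_0(1-2t\Pi wS_w).
\end{equation}

Write $w_k\rightsquigarrow w$ if $w_k\to w$ pointwise and $\int(1+|\eta|)|\hat w_k|\,d\eta$ is bounded. In this case $\Pi w_k\Pi\to\Pi w\Pi$ and $S_{w_k}\to S_w$ strongly. The measures $\hat w_k$ converge narrowly, and along subsequences so do $|\hat w_k|$. So $\widehat{S_0\Pi w_k}(\xi)$ converges for all but countably many $\xi$ along such a subsequence, and it is bounded by $C/(1+\xi)$. Hence $S_0\Pi w_k$ converges in $L^2$, and the limit is zero if $w=0$. By \eqref{resid}, $S_{w_k}\Pi w_k$ converges in $L^2$ too.

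Let $U_k(x,t')=e^{-(x-ct')^2/k}\,U(x-ct')$ and $w_k=U_k+v$ for $0\le t'\le t$. Then
\[
\partial_{t'}w_k-\partial_x(|\partial_x|w_k-w_k^2)=f_k:=\partial_x\big(U_k^2-cU_k-|\partial_x|U_k+2(U_k-U)v\big).
\]
Since $U^2-cU-|\partial_x|U=0$, both $f_k$ and the expression under $\partial_x$ tend to zero in the sense of $\rightsquigarrow$, with bounds uniform in $t'$. As $f_k$ is a derivative, we also get $I_+S_0\Pi f_k\to0$.

By \eqref{gerard}, $\Gamma(t+h,w)=\Gamma(t,\Phi_hw)$. Hence
\[
\frac d{dt'}\Gamma\big(t-t',w_k(t')\big)=d_w\Gamma[f_k]=\frac1{2\pi i}I_+S_{w_k}\Pi\big(f_k-2(t-t')f_k\,S_{w_k}\Pi w_k\big),
\]
where the resolvents are taken at time $t-t'$. By \eqref{resid} and the preceding remarks, this tends to zero boundedly. Thus $\Pi w_k(z,t)-\Gamma(t,w_k(0))\to0$. The same holds with $v=0$. We subtract the two statements and use the resolvent identity, with $U_k$ now taken at $t'=0$:
\[
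\Pi v(z,t)=\lim_{k\to\infty}\frac1{2\pi i}I_+S_{U_k+v_0}\Pi\big(v_0(1-2tS_{U_k}\Pi U_k)\big).
\]
The $L^2$ limit of $-2tS_{U_k}\Pi U_k$ solves \eqref{Req} with right-hand side $U$, so it equals $p-1$. Therefore $\Pi v=\frac1{2\pi i}I_+S_{u_0}\Pi(v_0p)$.

The operator $1-v_0R$ has the inverse $1-2tv_0S_{u_0}\Pi$. So $\tau\neq0$ and $S_{u_0}\Pi=-\eps R(1-v_0R)^{-1}$. This gives the first equality in \eqref{tau}. The second follows from \eqref{comm} and \eqref{affine}, since the first term in \eqref{comm} does not change $\Det$. The equation $\partial_z\tau=-i\tau\,\Pi v$ extends to the real axis by continuity, so $\tau$ does not vanish there either. Finally, $U(x-ct)=1-2\partial_x\arg(1-E)$.
\end{proof}

\section{Long-time behavior of the kernel}\label{s4}

From now on $z=x$ is real and $t\ge1$. Let $\gamma=e^{i\pi/4}\sqrt{\pi/t}$ and $\cE_0=\cE(\sqrt t\zeta)$. The function $\cE(\omega)-\log(i\omega)$ is entire. Its derivative $-2i\int_0^\infty e^{i\sigma^2-2i\omega\sigma}d\sigma$ is bounded on $\R$. Stationary phase gives
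\begin{equation}\label{Easy}
\cE(\omega)=\frac{e^{i\pi/4}\sqrt\pi}{\omega}e^{-i\omega^2}+O(\omega^{-2})\quad(\omega\to+\infty),\qquad
\cE(\omega)=-\frac i{4\omega^2}+O(\omega^{-4})\quad(\omega\to-\infty),
\end{equation}
and the second expansion can be differentiated. In particular, $\omega\cE(\omega)$ and $\Im\cE(\omega)$ are bounded.

The single integrals $F,F_\pm$ are $O(t^{-1/2})$ for all $\zeta$. If $\zeta$ stays in a compact subset of the interior of the interval of integration, they equal $\bar\gamma\phi_\zeta$ or $\gamma\bar\phi_\zeta$ up to $O(\eps)$. If $\zeta$ stays away from that interval, integration by parts gives full expansions, which begin with
\begin{equation}\label{nonstat}
F=i\eps\Big(\frac{\phi_b}{(b-\zeta)\omega_b}-\frac{\phi_a}{(a-\zeta)\omega_a}\Big)+O(\eps^2),\qquad F_-=\bar F,\qquad F_+=-\frac{i\eps\omega_0}\zeta\bar\phi_0+O(\eps^2).
\end{equation}
For $F_+$, the stationary point is $\zeta+\eps y'$. The region where $|\eps y'|$ is not small is absorbed by the polynomial weight in our $O$ notation, and we use this remark again below.

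Since $V-V^*=-\frac{it}\pi F\otimes F$, we can rewrite \eqref{R} as
\begin{equation}\label{R2}
R=\frac{V-EV^*}{1-E}+H+Y,\qquad Y=-\frac{its\,\omega_b}{\pi(1-E)\omega_0}F(y)F_+(y').
\end{equation}

\begin{proposition}\label{p-asy}
{\rm(i)} Uniformly for bounded $\zeta$,
\[
V=G^-_\zeta+\frac{\cE_a-\bar\cE_b}{2\pi}\phi^-_\zeta\otimes\phi^-_\zeta+O(t^{-1/2}),\qquad H=G^+_\zeta+\frac{\cE_0}{2\pi}\phi_\zeta^+\otimes\phi_\zeta^++O(t^{-1/2}),
\]
and $Y$, $\partial_xY$, $\partial_xV$, $\partial_xH$ are $O(t^{-1/2})$.

{\rm(ii)} On compact subsets of the gaps, $R=G_\zeta+\eps R_1(\zeta,E)+O(\eps^2)$ with $R_1$ smooth.

{\rm(iii)} On compact subsets of $(a,b)$,
\[
(1-E)R=G_\zeta-EG_\zeta^*+\frac1{2\pi P(\zeta)}\Big(\frac{r\bar\gamma\omega_b}s\,\phi_\zeta\otimes\chi_\zeta+\frac{s\zeta\gamma}{\omega_a}\,\chi_\zeta\otimes\phi_\zeta\Big)+O(\eps).
\]
The expansions in {\rm(ii)} and {\rm(iii)} can be differentiated in $x$ with the same errors.

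{\rm(iv)} For large $|\zeta|$, the operator $v_0R$ is conjugate, by a unimodular function, to one with kernel $-i1_{\zeta>0}\,v_0(y)1_{y<y'}$, up to an error of Hilbert--Schmidt norm at most $C(|\zeta|^{-1/2}+t^{-1/2})$. Moreover, $\Im R^c(y,y)=O(1)$ and
\[
p-1=O(|\zeta|^{-1}),\qquad Rv_0=O(|\zeta|^{-1}),\qquad\int Qv_0\,dy=O(t^{-1/2}|\zeta|^{-1}).
\]
\end{proposition}

\begin{proof}
\underline{The half-line.} The integral in \eqref{H} equals
\begin{equation}\label{Hexact}
-\log(d+i0)+C_t(\zeta+\eps y)-\int_0^d\frac{e^{-i(\zeta+\eps y)\sigma+i\eps\sigma^2/2}-1}\sigma\,d\sigma,
\end{equation}
where $C_t(\kappa)=\cE(\sqrt t\kappa)-\log(i\kappa)-\gamma_E$. We have $|C_t'|\le C\sqrt t$ and $|\Im C_t|\leq C$ on $\R$. Comparing with \eqref{Gplus}, we find, uniformly for all real $\zeta$,
\begin{equation}\label{Hall}
e^{-i\eps(y^2-y'^2)/2}H=G^+_\zeta+\frac{\cE_0}{2\pi}\phi_\zeta^+\otimes\phi_\zeta^++O(t^{-1/2}).
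\end{equation}
For bounded $\zeta$, removing the exponential factor costs $O(\eps\log(2t))$. On compact subsets of $(-\infty,0)$, \eqref{Hexact} and \eqref{Easy} give $H=G^+_\zeta+\eps H_1(\zeta)+O(\eps^2)$ and $\partial_\zeta(H-G_\zeta^+)=O(\eps)$, with $H_1$ smooth.

\smallskip
\underline{The band.} For a smooth amplitude $A$, let
\[
\cI[A]=-2it\iint_{a<\lambda<\mu<b}e^{i\varphi(\mu)-i\varphi(\lambda)}A(\lambda,\mu)\,d\lambda\,d\mu .
\]
Write $A=A(\zeta,\zeta)+(\mu-\zeta)A_1(\lambda,\mu)+(\lambda-\zeta)A_2(\lambda)$. Integrating by parts in $\mu$ and in $\lambda$, we get the exact identity
\begin{equation}\label{IA}
\begin{split}
\cI[A]={}&A(\zeta,\zeta)\,\cI[1]+\int_a^b\frac{A(\lambda,\lambda)-A(\zeta,\zeta)}{\lambda-\zeta}\,d\lambda\\
&-\omega_b\int_a^be^{-i\varphi}A_1(\lambda,b)\,d\lambda-\frac{A_2(a)}{\omega_a}\int_a^be^{i\varphi}\,d\lambda+i\eps\,\cI[\partial_\mu A_1-A_2'] .
\end{split}
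\end{equation}
Integration in $\lambda$ with $\sigma=\mu-\lambda$ fixed gives
\[
\cI[1]=\int_0^1\frac{e^{it(\sigma^2-2(\zeta-a)\sigma)}-e^{-it(\sigma^2-2(b-\zeta)\sigma)}}{\sigma}\,d\sigma .
\]
The same integral over $(0,\infty)$ equals $\int_a^b(\lambda-\zeta+i0)^{-1}d\lambda+\cE_a-\bar\cE_b$. The part over $(1,\infty)$ is $O(t^{-1/2})$ for all $\zeta$. It is $O(\eps)$ on compact subsets of $(a,b)$, where it has no stationary point.

Trivially $\eps\cI[A]=O(1)$, so \eqref{IA} gives $\cI[A]=O(1+|\cI[1]|)$. The last term in \eqref{IA} is therefore $O(\eps\log(2t))$ for bounded $\zeta$, and $O(\eps)$ on compact subsets of $(a,b)$. Taking $A=\phi^-_\lambda\otimes\phi^-_\mu$ proves the formula for $V$ in (i). The bounds on $Y$ hold because $\zeta$ cannot be close to both $[a,b]$ and $[0,\infty)$. The bounds on the derivatives follow from \eqref{DV} and \eqref{DF}.

If $\zeta$ stays away from $[a,b]$, repeated integration by parts expands $V$ in powers of $\eps$, with coefficients affine in $\omega_b/\omega_a=E/r$. Together with \eqref{nonstat} and the expansion of $H$, this gives (ii).

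On compact subsets of $(a,b)$, stationary phase in \eqref{IA} and \eqref{Easy} give
\[
2\pi V=2\pi G_\zeta^-+\frac{\gamma\,\phi_a\otimes\phi_\zeta}{(\zeta-a)\omega_a}-\frac{\bar\gamma\omega_b\,\phi_\zeta\otimes\phi_b}{b-\zeta}+O(\eps),\qquad
2\pi(1-E)Y=-\frac{s\bar\gamma\omega_b}{\zeta}\phi_\zeta\otimes\phi_0+O(\eps).
\]
Insert these in \eqref{R2}. The terms of order $t^{-1/2}$ in $2\pi(1-E)R$ are
\[
\bar\gamma\omega_b\,\phi_\zeta\otimes(rk_a+sk_0-k_b)+\gamma\omega_a^{-1}(rk_b-k_a)\otimes\phi_\zeta,
\]
and \eqref{three} yields (iii). We have $\partial_x\cI[A]=\cI[i(\mu-\lambda)A]$, and the $x$-derivatives of $\omega_bF$, $F_-/\omega_a$, $F_+/\omega_0$ are likewise integrals of the same type. So the expansions can be differentiated.

\smallskip
\underline{Large $|\zeta|$.} One integration by parts gives $V=O(|\zeta|^{-1})$ and $F,F_-=O(\eps|\zeta|^{-1})$. Hence $R-H$ and $p-1$ are $O(|\zeta|^{-1})$. The integral in \eqref{Gplus} equals $-2\pi i1_{\zeta>0}1_{d<0}+k_\pm(\zeta d)$, where $\pm$ is the sign of $\zeta$. The functions $k_\pm$ are fixed and belong to $L^2(\R)$, being logarithmic at $0$ and $O(1/|\cdot|)$ at infinity. With \eqref{Hall} and \eqref{Hexact}, this proves the first two assertions of (iv).

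For the last two assertions, we use the identities
\[
\big(\partial_{y'}+i\zeta+i\eps y'\big)J=\frac1{y-y'+i0},\qquad\big(\partial_{y'}+i\zeta+i\eps y'\big)(\Theta F_+)=\eps\omega_0 .
\]
Pair them with the Schwartz function $\bar\Theta v_0$ and integrate by parts. By the description of $H$ just obtained, $J$ maps Schwartz functions to $O(1)$ functions uniformly in $\zeta$. Hence $\zeta Hv_0=O(1)$ and $\zeta\int F_+v_0\,dy=O(t^{-1/2})$.
\end{proof}

\section{Soliton resolution: proof of Theorem \ref{th1}}\label{s5}

We take $t$ large and cover the $\zeta$-axis by five regions. Let $\kappa$ be the distance from $\zeta$ to the nearest edge, and let $\Lambda=1+|\log(\kappa+t^{-1/2})|$.

\subsection{Large $|\zeta|$}\label{far}

A Volterra operator $K$ of Hilbert--Schmidt class has $\det_2(1-K)=1$. By Proposition \ref{p-asy}(iv), $\det_2(1-v_0R)$ is close to $1$ and $(1-v_0R)^{-1}$ is uniformly bounded when $|\zeta|$ and $t$ are large. Write
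\[
(1-v_0R)^{-1}(v_0p)=v_0+(1-v_0R)^{-1}v_0\big(Rv_0+p-1\big).
\]
Since $Q=O(t^{-1/2})$, formula \eqref{tau} gives
\begin{equation}\label{farbound}
|\Pi v|\le Ct^{-1/2}|\zeta|^{-1}.
\end{equation}

\subsection{Compact subsets of $(0,\infty)$}

Here $R=G_\zeta+O(t^{-1/2})$ and $Q=\gamma\omega_0^{-1}\Theta(x-ct)\bar\phi_\zeta+O(\eps)$. By \eqref{nonstat} and \eqref{edges},
\[
p=-\frac{\chi_\zeta}{\zeta-a}\Big(1+\frac1{(\zeta-b)(1-E)}\Big)+O(\eps).
\]
Since $D(\zeta)\neq0$, formula \eqref{tau} gives $\Pi v=-\frac{\gamma}{2\pi}\beta(\zeta)\Xi+O(\eps)$. Thus $v=u_{\rm rad}+O(\eps)$. Comparing with \eqref{farbound} as $t\to\infty$, we also see that $\beta(\lambda)$ is bounded as $\lambda\to+\infty$.

\subsection{Compact subsets of the gaps}

By Proposition \ref{p-asy}(ii), $\tau=D(\zeta)+\eps\tau^{(1)}(\zeta,E)+O(\eps^2)$ with $\tau^{(1)}$ smooth, and this expansion can be differentiated. Away from the eigenvalues it gives $v=O(\eps)$.

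To compute $\tau^{(1)}$ at $\zeta=\lambda_j$, let $\psi=\psi_j$ and $f=v_0\psi$. Then $f$ is a Schwartz function and $\tilde f=(\mu-\lambda_j)\tilde\psi$. Put
\[
h_1=r\tilde\psi(a)+s\tilde\psi(0)-\tilde\psi(b),\qquad h_2=r\tilde\psi(b)-\tilde\psi(a),\qquad h_3=s\tilde\psi(a)-r\tilde\psi(0).
\]
By \eqref{three} and \eqref{wu}, $(h_1,h_2,h_3)=(r/s,\,s\lambda_j,\,b-\lambda_j)h$ with $|h|^2=1/P(\lambda_j)$. The solution of \eqref{bvp} is
\[
\tilde g=\tilde\psi+\frac{i\eps\tilde\psi'}{\mu-\lambda_j}+\Big(\frac{h_1}{1-E}+O(\eps)\Big)\omega_be^{-i\varphi}1_{[a,b]}+O(\eps^2),
\]
where the last error is measured in $L^2(\Sigma)$. We pair this with $\tilde f$ and integrate the oscillatory term by parts:
\[
\langle R_1f,f\rangle=i\Big(\int_\Sigma\tilde\psi'\,\overline{\tilde\psi}\,d\mu+h_1\overline{\tilde\psi(b)}\Big)+\frac{iE}{1-E}\,\frac{h_1\bar h_2}r .
\]
Since $|\tilde\psi(a)|^2+|\tilde\psi(0)|^2=|h_1+\tilde\psi(b)|^2+|h_3|^2$, the real part of the expression in parentheses is
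\[
-\frac{|h_1|^2+|h_3|^2}2=-\frac12\Big(\frac1{|\lambda_j|}+\frac1{(a-\lambda_j)(b-\lambda_j)}\Big).
\]
Also $h_1\bar h_2/r=-1/((a-\lambda_j)(b-\lambda_j))$. Define
\begin{equation}\label{xj}
x_j=-\Im\Big(\int_\Sigma\tilde\psi'\,\overline{\tilde\psi}\,d\mu+h_1\overline{\tilde\psi(b)}\Big).
\end{equation}
Then $\langle R_1f,f\rangle=x+2\lambda_jt-\tau_j$, with $\tau_j$ as in \eqref{breather}. By Proposition \ref{p-spec}(ii), $\tau^{(1)}(\lambda_j,E)$ is $D'(\lambda_j)$ times this quantity. Since $\zeta-\lambda_j=-\eps(x+2\lambda_jt)$, we obtain near $\lambda_j$
\begin{equation}\label{nearj}
\tau=-\eps\frac{D(\zeta)}{\zeta-\lambda_j}\Big(\tau_j+O(\eps+|\zeta-\lambda_j|)\Big),
\end{equation}
with the same bound on the $x$-derivative of the error. As $|\tau_j|\ge C^{-1}(1+t|\zeta-\lambda_j|)$, it follows that $v=B_j+O(\eps)$ near $\lambda_j$. Everywhere on the line,
\begin{equation}\label{Btail}
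|B_j|\le C(1+t|\zeta-\lambda_j|)^{-1}.
\end{equation}

\subsection{The interval $I$}

Let $\ell=\ell_0+(\cE_a-\bar\cE_b)/2\pi$ and $\Delta_0=D_0-n\ell$. The logarithmic singularities in $\ell$ cancel. Indeed, $\Im\ell=O(1)$ and $|\Re\ell|=\Lambda/2\pi+O(1)$.

We claim that $|\Delta_0|$ is bounded below on $I$. Near an edge $e$ with $n(e)\ne0$ we even have $|\Delta_0|\ge\Lambda/C$. Near an edge with $n(e)=0$ we have $n\ell=O(\kappa|\log\kappa|)$, while $D_0(e)\neq0$ by Proposition \ref{p-spec}(i). Elsewhere $\Delta_0=D+O(t^{-1/2})$. This proves the claim.

By \eqref{R2} and Proposition \ref{p-asy}(i),
\[
R=\Greg_\zeta+\frac{\ell-E\bar\ell}{1-E}\phi\otimes\phi+O(t^{-1/2}),\qquad
\partial_xR=\frac{iE(\ell-\bar\ell)}{(1-E)^2}\phi\otimes\phi+O(t^{-1/2}).
\]
By \eqref{affine}, $\Det$ is affine in the coefficient of $\phi\otimes\phi$. So its differential at $R$ is $O(\Lambda)$, and its derivative in the direction $\phi\otimes\phi$ is $-n+O(t^{-1/2})$. Therefore
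\begin{equation}\label{uniform}
(1-E)\tau=\Delta_0-E\bar\Delta_0+O(\Lambda t^{-1/2}),\qquad\partial_x\big((1-E)\tau\big)=-iE\bar\Delta_0+O(\Lambda t^{-1/2}).
\end{equation}
Proposition \ref{p-tau} now gives
\begin{equation}\label{uD0}
u=U(x-ct-2\arg\Delta_0)+O\big(\Lambda t^{-1/2}/|\Delta_0|\big).
\end{equation}

Let $\Delta$ be $D$ times the expression under $\operatorname{Arg}$ in \eqref{theta}. By Proposition \ref{p-spec}(iii), $e^{i\theta}=\bar\Delta/\Delta$ and
\[
2\pi(\Delta-\Delta_0)=\Big(1_{\zeta<b}\frac N{s\zeta}+n\Big)\cE_a-\Big(1_{\zeta>a}\frac{r\bar N}{s\zeta}+n\Big)\bar\cE_b .
\]
By \eqref{Nn}, the first coefficient vanishes at $a$ and the second at $b$. Since $\omega\cE(\omega)$ is bounded, $\Delta-\Delta_0=O(t^{-1/2})$. So we may replace $-2\arg\Delta_0$ by $\theta$ in \eqref{uD0}.

Next we bound $\theta-\theta_\infty=-2\operatorname{Arg}(\Delta/D)$. If $\kappa\ge t^{-1/4}$, or if $\zeta$ is near an edge with $n(e)=0$, then $\Delta/D=1+O(t^{-1/4})$. In the remaining case, $\Delta$ and $D$ have bounded imaginary parts, and their real parts have the same sign and modulus at least $C^{-1}\log t$. This proves the second bound in \eqref{Linf}.

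It remains to find the term of order $t^{-1/2}$ on compact subsets of $(a,b)$. Put
\[
\xi=x-ct+\theta_\infty(\zeta),\qquad Z=re^{i\xi},\qquad W=\frac{\gamma\beta(\zeta)}{2\pi P(\zeta)\omega_a}.
\]
Apply \eqref{affine} to Proposition \ref{p-asy}(iii). For any $K=\Greg_\zeta+\ell'\phi\otimes\phi$ we have $\langle\cA(K)\chi_\zeta,\phi\rangle=N$ and $\langle\cA(K)\phi,\chi_\zeta\rangle=\bar N$. Hence
\[
(1-E)\tau=D\big(1-Z-s^{-1}Z\bar W-s\zeta W\big)+O(\eps),
\]
and this can be differentiated. Using $|1-Z|^{-2}=U(\xi)/s^2$, we get
\begin{gather*}
\arg\big((1-E)\tau\big)=\arg D+\arg(1-Z)-\tfrac12U(\xi)\vartheta+O(\eps),\\
\vartheta=-\frac2s\Im\Big(W\big[(b-\zeta)+(\zeta-a)\bar Z\big]\Big).
\end{gather*}
On the other hand, \eqref{theta} and \eqref{Easy} give $\theta=\theta_\infty+\vartheta+O(\eps)$. Therefore
\[
u=U(\xi)+\partial_x\big(U(\xi)\vartheta\big)+O(\eps)=U(x-ct+\theta)+U(\xi)\partial_x\vartheta+O(\eps).
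\]
Up to $O(\eps)$, the derivative $\partial_x$ multiplies $W$ by $i(\zeta-a)$ and $W\bar Z$ by $i(\zeta-b)$. Since $U(\xi)(1-\bar Z)=s\rho(\xi)$,
\[
U(\xi)\partial_x\vartheta=-2(\zeta-a)(b-\zeta)\Re\big(W\rho(\xi)\big)+O(\eps)=u_{\rm rad}+O(\eps).
\]

\subsection{A neighborhood of $\zeta=0$}

We use the decomposition \eqref{reg} with $\phi=\phi^+_\zeta$. Put $\ell=\ell_0+\cE_0/2\pi$ and $\Delta_0=D_0-n\ell$. Proposition \ref{p-asy}(i) gives $R=\Greg_\zeta+\ell\,\phi\otimes\phi+O(t^{-1/2})$ and $\partial_xR=O(t^{-1/2})$. As above, on a small neighborhood of $0$ the real part of $\Delta_0$ stays away from zero, and $|\Delta_0|\geq\Lambda/C$ if $n(0)\neq0$. Moreover $\tau=\Delta_0+O(\Lambda t^{-1/2})$ and $\partial_x\tau=O(\Lambda t^{-1/2})$. Hence $v=O(\Lambda t^{-1/2}/|\Delta_0|)$.

\subsection{Completion of the proof}

Outside $I$ we have $\theta\in2\pi\mathbb Z$. So the five regions and \eqref{Btail} give the first bound in \eqref{Linf}. The logarithm is absent if $n$ vanishes at none of the three edges. Each $n(e)$ is an entire function of $v_0$ with the nonzero linear part $\int v_0|\phi_e|^2dy$. Hence this condition holds on an open dense set.

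Let $w$ be the function under the norm in \eqref{L2}. Our estimates and the boundedness of $\beta$ on $\Sigma$ show that
\[
\sqrt t\,|w|\le C(1+|\log\kappa|)\ \text{ for bounded }\zeta,\qquad \sqrt t\,|w|\le C|\zeta|^{-1}\ \text{ for large }|\zeta| .
\]
For each fixed $\zeta$ that is neither an edge nor an eigenvalue, we have proved $w=O(\eps)$. For $\zeta\in I\setminus[a,b]$ this also uses $\theta-\theta_\infty=O(\eps)$, which follows from \eqref{Easy}. Since $\|w\|^2_{L^2}=2\int t|w|^2d\zeta$, dominated convergence gives \eqref{L2}. Theorem \ref{th1} is proved.

\section{Size of the modulation: proofs of Theorems \ref{th2} and \ref{th3}}\label{s6}

\subsection{Boundedness}

The function $\theta_\infty$ is bounded and continuous by Proposition \ref{p-spec}(iii). On bounded time intervals, Theorem \ref{th2}(i) follows by integrating the equation $v_t=\partial_x(|\partial_x|v-v^2-2Uv)$. For large $t$ we use
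\[
\int_{x_1}^{x_2}v\,dx=2\arg\tau(x_1,t)-2\arg\tau(x_2,t).
\]
It suffices to bound the oscillation of $\arg\tau$ in each of the finitely many regions of Section \ref{s5}.

For large $|\zeta|$, the factor $\det_2(1-v_0R)$ is close to $1$, and $\Im R^c(y,y)=O(1)$. Near $\lambda_j$ we use \eqref{nearj} and $\Im\tau_j>0$. Near $0$ we have $\tau=\Delta_0(1+o(1))$, and $\Re\Delta_0$ does not vanish. On $I$, \eqref{uniform} gives
\[
\tau=\Delta_0\,\frac{1-E\bar\Delta_0/\Delta_0}{1-E}\,(1+o(1)).
\]
Here $|E|=r<1$, and $-2\arg\Delta_0-\theta_\infty$ is within $o(1)$ of a constant. On the remaining compact sets, $\tau=D(\zeta)(1+o(1))$ with $D$ continuous and nonzero. This proves Theorem \ref{th2}(i).

\subsection{Winding}

By Proposition \ref{p-spec}(iii), $m=\theta_\infty(b)/2\pi$ is an integer. By \eqref{thinf}, $m\ge1$ unless $\beta$ vanishes identically on $(a,b)$. By \eqref{Nn}, $m\geq1$ on the open dense set where $n(a)\ne0$.

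Let $m\ge1$. Given $t$ and $x_0$, choose $\lambda\in[a,b]$ with $\theta_\infty(\lambda)=\pi+ct-x_0$ modulo $2\pi$. By \eqref{Linf}, \eqref{Btail}, and the uniform continuity of $\theta_\infty$, we have $u=U(x-x_0+\pi)+o(1)$ for $|x+2t\lambda|\le\pi$, uniformly in $x_0$. Since $U$ has its maximum at $0$ and its minimum at $\pi$, we get \eqref{inst}.

The functions $B_j$ and $u_{\rm rad}$ are bounded in $L^2$. So Theorem \ref{th1} gives
\[
\|v\|_{L^2}=\big\|U\big(x-ct+\theta_\infty(\zeta)\big)-U(x-ct)\big\|_{L^2}+o(\sqrt t).
\]
Insert $U=\sum_{k\in\mathbb Z}r^{|k|}e^{ikx}$ and change the variable to $\zeta$. The Riemann--Lebesgue lemma removes the off-diagonal terms and leaves \eqref{growth}. The limit is positive because $\theta_\infty$ is continuous and not constant. Theorem \ref{th2} is proved.

\subsection{The time scale of the instability}

Let $v_0=\delta g$. For $t\le1$, the energy estimate \eqref{energy} gives $\|v\|_{H^2}\le C\delta$. For $t\ge1$, Proposition \ref{p-asy}(i) and (iv) show that the Hilbert--Schmidt norm of $v_0R$ is at most $C\delta\log(2t)$ for all $x$. This is at most $1/2$ if $t\le e^{c_0/\delta}$ and $c_0$ is small. Since $p=O(t^{1/2})$ and $Q=O(t^{-1/2})$, formula \eqref{tau} gives $|v|\le C\delta$.

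Now let $\int Ug\,dx\ne0$. On $[a,b]$ we have $|\phi_\lambda|^2=U$, so
\[
D_0=1+O(\delta),\qquad n=\delta\int Ug\,dx+O(\delta^2),\qquad\Re D=D_0-\frac n{2\pi}\log\frac{b-\lambda}{\lambda-a}.
\]
Hence $\Re D$ vanishes at some $\lambda_*\in(a,b)$ whose distance to the edges is at least $e^{-C_1/\delta}$. At this point $D=in/2$ is purely imaginary, and its modulus is of order $\delta$.

Let $t\ge e^{4C_1/\delta}$ and $|x+2t\lambda_*|\le\pi$. Then $\kappa\geq\frac12t^{-1/4}$, so $\Delta_0=D(\lambda_*)+O(t^{-1/4})$. The constants in \eqref{uniform} are uniform for $\delta\le1$. Therefore
\[
u=U(x-ct+\pi)+O(\delta^{-1}t^{-1/4})
\]
on this interval of length $2\pi$. The error is smaller than $\delta$ for small $\delta$. Theorem \ref{th3} is proved.

\appendix
\section{Global existence}\label{app}

\begin{proposition}
For real $v_0\in H^\infty(\R)$, the equation
\[
v_t=\partial_x(|\partial_x|v-v^2)+h,\qquad h=-2\partial_x\big(U(x-ct)v\big),
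\]
has a unique solution $v\in C^\infty(\R,H^\infty(\R))$ with $v(0)=v_0$.
\end{proposition}

\begin{proof}
The problem is locally well-posed in $H^2(\R)$, with an existence time that depends only on the $H^2$ norm of the data \cite[Theorem 1.1(a)]{Jo}. Higher regularity is propagated by the usual energy estimate
\begin{equation}\label{energy}
\frac d{dt}\|v\|_{H^k}^2\le C_k(1+\|v\|_{H^2})\|v\|_{H^k}^2,\qquad k\ge2 .
\end{equation}
It remains to bound $\|v\|_{H^2}$ on bounded time intervals. As in \cite{ILS}, we use functionals that are conserved when $h=0$:
\[
\|v\|^2_{L^2},\qquad I_{1/2}=\int\Big(\frac12v|\partial_x|v-\frac13v^3\Big)dx,\qquad I_k=\|L_v^k\Pi v\|_{L^2}^2\quad(k=1,2).
\]
Their time derivatives are their variations in the direction $h$. The highest-order terms in these variations are $\int Uv_x|\partial_x|v\,dx$ and $\Re\langle U\partial_x^{k+1}\Pi v,\partial_x^k\Pi v\rangle$. The commutator $[\Pi,U]$ is smoothing. Using this and one integration by parts, we bound them by $C\|v\|^2_{H^{1/2}}$ and $C\|v\|^2_{H^k}$. The other terms are handled by the Gagliardo--Nirenberg inequalities. We obtain
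\begin{align*}
\Big|\frac d{dt}\|v\|^2_{L^2}\Big|&\le C\|v\|_{L^2}^2,&\Big|\frac{dI_{1/2}}{dt}\Big|&\le C(1+\|v\|_{L^2})\|v\|^2_{H^{1/2}},\\
\Big|\frac{dI_1}{dt}\Big|&\le C(\|v\|_{H^{1/2}})(1+\|\Pi v\|_{L^\infty})\|v\|_{H^1}^2,&\Big|\frac{dI_2}{dt}\Big|&\le C(\|v\|_{H^1})\|v\|_{H^2}^2 .
\end{align*}
Each functional controls the corresponding norm once the preceding norm is bounded. In the third inequality we use the Brezis--Gallou\"et bound
\[
\|\Pi v\|_{L^\infty}\le C(1+\|v\|_{H^{1/2}})\log^{1/2}(2+\|v\|_{H^1}).
\]
Gronwall's lemma, applied four times, completes the proof.
\end{proof}

\end{document}
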